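\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\B}{\mathfrak B}
\newcommand{\D}{\mathcal D}

\title[Simplicity in Higher Rank]{Simplicity in Higher Rank:\\ Lattices in Products of Buildings and Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

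\begin{document}

\begin{abstract}
We show that the product of any irreducible infinite right-angled building of constant finite thickness at least $9$ with a suitable regular tree admits a free cocompact action of a simple group. It follows that there are finitely presented simple groups of every cohomological dimension $d\geq 2$. They can be chosen to act geometrically on a product of two $\delta$-hyperbolic spaces, or properly on a product of $d$ trees and no fewer. We also prove a nonpositively curved Boone--Higman theorem: every virtually special group embeds in a simple group that acts geometrically on a CAT(0) cube complex.
\end{abstract}

\maketitle
\tableofcontents

\section*{Table of Standing Notation}
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|}
\hline
$L$, $S$ & finite simple graph, its vertex set (the types)\\ \hline
$s\nsim t$ & $s$ and $t$ are distinct and not adjacent in $L$\\ \hline
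$F=\{0,\dots,q-1\}$, $m=q-1$ & the colors; $q$ is the thickness\\ \hline
$G$, $X$ & graph product of copies of $\Z/q$ over $L$, its building\\ \hline
$\La$, $\kappa\colon X\to Y$ & kernel of $G\to(\Z/q)^S$, quotient map by $\La$\\ \hline
$P_s(c)$, $P^*_s(c)$ & $s$-panel of the chamber $c$, the same without $c$\\ \hline
$\sigma(g,c)$ & permutation of types induced by $g$ at $c$\\ \hline
$p\colon Z\to Y$, $\iota$ & finite cover of degree $n$, involution of $Z$\\ \hline
$T$ & $n$-regular tree\\ \hline
$\G$, $M$ & lattice acting on $X\times T$, its finite residual\\ \hline
\end{tabular}
\end{center}

\section{Introduction}

Margulis proved that an irreducible lattice in a centerless semi-simple Lie group of higher rank is just infinite. Such a lattice is linear, hence residually finite, and so it is never simple. In the 1990s Wise \cite{Wise} and Burger and Mozes \cite{BM2} found that lattices in a product of two trees need not be residually finite. Burger and Mozes also proved a normal subgroup theorem in this setting, and so obtained the first finitely presented torsion-free simple groups.

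Fern\'os and Balasubramanya \cite{FB} have recently proposed groups acting acylindrically, or more generally AU-acylindrically, on finite products of $\delta$-hyperbolic spaces as a common framework for acylindrically hyperbolic groups and $S$-arithmetic lattices with rank-one factors. Neither of these two families contains a simple group, but the framework also contains the Burger--Mozes groups. It is natural to ask whether simplicity is an accident of low dimension or a general feature of higher rank. We show that it is a general feature. One of the two trees may be replaced by any sufficiently thick irreducible right-angled building, and the resulting simple groups are as rich in subgroups as right-angled Artin groups are.

Few finitely presented infinite simple groups are known to have finite-dimensional geometry. The relatives of Thompson's groups contain free abelian groups of infinite rank. The simple Kac--Moody groups of Caprace and R\'emy \cite{CR} are lattices in products of two buildings, but they are nonuniform and have arbitrarily large finite subgroups. The Burger--Mozes groups and the $\widetilde C_2$-lattices of Titz Mite and Witzel \cite{TW} are two-dimensional. The closest precedent known to us is the construction by Amir and Lazarovich \cite{AL} of simple uniform lattices in the product of a tree with certain two-dimensional Davis complexes. Irreducible lattices in products with a right-angled building as a factor were studied by Hughes \cite{Hughes}. If finite presentability is not required, then finitely generated simple groups of every cohomological dimension $d\geq2$ were constructed by Fournier-Facio and Sun \cite{FS}.

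A second motivation comes from the Boone--Higman problem of embedding groups in finitely presented simple groups. Such embeddings are known for virtually special groups \cite{BBM} and for hyperbolic groups \cite{BBMZ}. The simple groups in these theorems are of Thompson type, so the curvature of the original group is lost in the embedding. For virtually special groups we show that nonpositive curvature can be kept.

We follow the outline of Burger and Mozes: a lattice is shown to be just infinite and not residually finite. For the first half we apply the normal subgroup theorem of Bader and Shalom \cite{BS}. Its hypotheses are checked by a local criterion for buildings, modeled on the one for trees in \cite[Section 3.3]{BM1} and on Tits' argument that normal subgroups are chamber-transitive (see \cite[Chapter 6]{AB}). The second half uses Wise's insight that irreducibility forces a stabilizer to be inseparable \cite{Wise}, in the form given to it in \cite{CKRW}. The main new ingredient is the construction of the lattice. It comes from an involution of a finite cover of $Y=\La\backslash X$ that is defined one sheet at a time, and it works in the same way in every dimension.

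\section{Main Theorems}

Let $L$ be a finite simple graph. We call $L$ \emph{irreducible} if it has at least two vertices and is not a join. For $q\geq 2$, the regular right-angled building of type $L$ and thickness $q$ is a locally finite CAT(0) cube complex, whose definition is recalled in Section~\ref{sec:buildings}.

\begin{thmA}[Simple lattices]\label{thmA}
Let $L$ be irreducible, let $q\geq 9$, and let $X$ be the right-angled building of type $L$ and thickness $q$. There are a regular tree $T$ of finite valence and a simple group that acts freely and cocompactly on $X\times T$, preserving the factors and the types in $X$.
\end{thmA}

For example, $X$ may be one of Bourdon's Fuchsian buildings. We say that a group is \emph{virtually special} if it has a finite index subgroup that embeds in a finitely generated right-angled Artin group (compare \cite{HW1}). This includes all finitely generated Coxeter groups \cite{HW2} and all cubulated hyperbolic groups, such as the fundamental groups of closed hyperbolic $3$-manifolds \cite{Agol}.

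\begin{thmA}[Embedding theorem]\label{thmB}
Every virtually special group embeds in a simple group that acts properly and cocompactly on a CAT(0) cube complex. For a finitely generated right-angled Artin group, the simple group can be taken to be torsion-free.
\end{thmA}

These simple groups are therefore finitely presented, of type $F_\infty$, and biautomatic \cite{NR,Sw}. The next result produces simple groups of every dimension within the class of \cite{FB}. Recall that geometric actions are acylindrical and that proper actions are AU-acylindrical.

\begin{thmA}[Dimension and number of factors]\label{thmC}
Let $d\geq 2$. In each of the following cases there is a simple group as described that has a finite classifying space and cohomological dimension $d$.
\begin{enumerate}
\item The group acts freely and cocompactly, with general type factors, on a product of two proper $\delta$-hyperbolic spaces.
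\item The group acts on a product of $d$ trees with general type factors and quasi-isometrically embedded orbits. It does not act properly on a product of fewer trees.
\end{enumerate}
\end{thmA}

To our knowledge, these are the first finitely presented simple groups of finite cohomological dimension greater than $3$. The trees in (2) are in general not locally finite, and our method does not address the following.

\begin{question}
Can a simple group act geometrically on a product of three unbounded proper $\delta$-hyperbolic spaces? Does every cocompactly cubulated group embed in a simple one?
\end{question}

\noindent\textbf{Structure of the paper:} Section~\ref{sec:basics} collects facts about buildings, permutation groups and lattices. Section~\ref{sec:local} proves the local criterion. The lattice is constructed and shown to be just infinite in Section~\ref{sec:lattice}. In Section~\ref{sec:nonRF} we show that it is not residually finite, which proves Theorem~\ref{thmA}. Theorem~\ref{thmC} and the second statement of Theorem~\ref{thmB} are deduced in Section~\ref{sec:examples}. The first statement of Theorem~\ref{thmB} needs lattices that do not preserve types, and is proved in Section~\ref{sec:virtual}.

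\section{Basics}\label{sec:basics}

\subsection{Right-angled buildings}\label{sec:buildings}
Let $L$ be irreducible with vertex set $S$, whose elements we call \emph{types}. Write $s\nsim t$ if $s$ and $t$ are distinct and not adjacent. Irreducibility says that the graph defined by $\nsim$ is connected and has an edge. Identify the set of \emph{colors} $F=\{0,\dots,q-1\}$ with $\Z/q$. Let $G$ be the graph product over $L$ of copies $G_s$ of $\Z/q$, and for $J\subset S$ let $G_J=\langle G_s:s\in J\rangle$.

The \emph{building} $X$ has a vertex for each coset $gG_J$, where $J$ is a possibly empty clique. For cliques $J\subset J'$ it has a cube with vertices $gG_I$, $J\subset I\subset J'$. It is a locally finite CAT(0) cube complex, and it is $\delta$-hyperbolic if $L$ has no induced $4$-cycle \cite{Davis,Meier}. The edge from $gG_J$ to $gG_{J\sqcup\{s\}}$ has \emph{type} $s$, as does the hyperplane dual to it. Hyperplanes that cross have adjacent types.

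The vertices with $J=\varnothing$, that is, the elements of $G$, are the \emph{chambers}. The \emph{$s$-panel} of a chamber $c$ is the set $P_s(c)=cG_s$ of $q$ chambers, and the vertex $cG_s$ is its \emph{center}. We put $P_s^*(c)=P_s(c)\setminus\{c\}$. A \emph{gallery of type} $s_1\cdots s_l$ is a sequence of chambers $c_0,\dots,c_l$ with $c_i\in P^*_{s_i}(c_{i-1})$. We regard it as an edge path through the centers of these panels. A word in $S$ is \emph{reduced} if between any two occurrences of a letter $s$ there is a letter $t\nsim s$. By the normal form in graph products, any two chambers are joined by a gallery of reduced type. There are reduced words of every length.

The kernel $\La$ of $G\to(\Z/q)^S$ acts freely and cocompactly on $X$. Let $\kappa\colon X\to Y$ be the quotient map. If $\mathrm{Cone}(F)$ denotes the star with center $*$ and set of leaves $F$, then
$$Y=Y(F)=\big\{y\in \mathrm{Cone}(F)^S:\ \{s:y_s\notin F\}\text{ is a clique}\big\}.$$
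The chambers of $Y$ are the points $x\in F^S$, and we write $\bar k$ for the chamber all of whose coordinates equal $k$. The edge of type $s$ at $x$ is denoted $e_s(x)$. An edge of type $s$ along which $y_s$ runs from $k$ to $*$ has \emph{color} $k$, as do its lifts and their dual hyperplanes. In $Y$ or in any cover of $Y$, a gallery is specified by its first chamber and a list of instructions $s\to k$, meaning ``move in the $s$-panel to the chamber with $s$-coordinate $k$''.

For a nonempty $F'\subset F$, the subcomplex $Y(F')$ is a retract of $Y$. Hence each component of its preimage in $X$ is a universal cover of $Y(F')$, and so is a building of thickness $|F'|$.

Let $g$ be a cubical automorphism of $X$ that preserves the set of chambers. At each chamber $c$ it induces $\sigma(g,c)\in\Aut(L)$, defined by $gP_s(c)=P_{\sigma(g,c)s}(gc)$. If $g$ fixes every chamber then $g=1$, since each vertex is determined by the set of chambers nearest to it. For $Q\leq\Aut(L)$, let $\Aut_Q(X)$ be the group of those $g$ with $\sigma(g,c)\in Q$ for all $c$. It is a totally disconnected locally compact group. Only $Q=1$, the type-preserving case, is needed before Section~\ref{sec:virtual}.

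\subsection{Alternating groups}
Fix $m\geq5$ with $m\neq6$. Let a group $K$ act on sets $\Omega_1,\dots,\Omega_j$ of cardinality $m$. We say that $K$ acts \emph{fully} on $(\Omega_1,\dots,\Omega_j)$ if its image in $\prod\Sym(\Omega_i)$ contains $\prod\Alt(\Omega_i)$. The following is standard.

\begin{lemma}\label{lem:full}\
\begin{enumerate}
\item $K$ acts fully on $(\Omega_1,\dots,\Omega_j)$ if and only if it acts fully on each $\Omega_i$ and no two of them are isomorphic as $K$-sets. In particular, fullness can be checked on pairs.
\item If $K$ acts fully, then so does each normal subgroup of index less than $m!/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Necessity is clear. For sufficiency, replace $K$ by its image. The derived subgroup $K'$ lies in $\prod\Alt(\Omega_i)$ and maps onto each factor. By Goursat's Lemma, its image in $\Alt(\Omega_1)\times\Alt(\Omega_2)$ is either everything or the graph of an isomorphism. As $m\neq6$, such an isomorphism is induced by a bijection, which we use to identify $\Omega_1$ with $\Omega_2$. Every $(k_1,k_2)$ in the image of $K$ then normalizes the diagonal, so $k_1^{-1}k_2$ centralizes $\Alt(\Omega_1)$ and $k_1=k_2$. This contradicts the hypothesis. Thus $K'$ maps onto each pair of factors. For each $i\geq2$ we may therefore choose elements of $K'$ with trivial $i$-th coordinate and arbitrary first coordinate. Since $\Alt(\Omega_1)$ is perfect, their iterated commutators generate the first factor. The other factors are obtained in the same way.

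(2) The image of the subgroup meets each simple factor $\Alt(\Omega_i)$ in a normal subgroup of index less than $m!/2$, hence contains it.
\end{proof}

\subsection{Lattices and finite quotients}
A noncompact locally compact group is \emph{just noncompact} if all its nontrivial closed normal subgroups are cocompact. An infinite group is \emph{just infinite} if all its nontrivial normal subgroups have finite index.

\begin{theorem}[{\cite[Theorem 1.1]{BS}}]\label{thm:NST}
Let $H_1,H_2$ be nondiscrete, compactly generated, totally disconnected, locally compact second countable groups that are just noncompact. Then every cocompact lattice in $H_1\times H_2$ with dense projections to both factors is just infinite.
\end{theorem}

A subgroup is \emph{separable} if it is closed in the profinite topology. Centralizers in a residually finite group are separable. We include the short proof of the next lemma.

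\begin{lemma}[{\cite{CKRW}}]\label{lem:sep}
A separable commensurated subgroup $A$ of a finitely generated group $\G$ has a finite index subgroup that is normal in $\G$.
\end{lemma}

\begin{proof}
Let $\Sigma\ni1$ be a finite symmetric generating set. The subgroup $A_0=\bigcap_{\gamma\in\Sigma}\gamma^{-1}A\gamma$ is separable and of finite index in $A$. So there is a finite index normal subgroup $N$ of $\G$ with $A\cap N\leq A_0$. Then $\gamma(A\cap N)\gamma^{-1}\leq A\cap N$ for every $\gamma\in\Sigma$.
\end{proof}

\begin{lemma}\label{lem:simple}
Let $\G$ be finitely generated, just infinite and not residually finite. Suppose that $\G$ acts vertex-transitively on a locally finite tree $T$ of valence at least $3$. Then the intersection $M$ of all finite index subgroups of $\G$ is simple and has finite index.
\end{lemma}

\begin{proof}
Since $M\neq1$, it has finite index. Thus $M$ is finitely generated, has no proper finite index subgroup, and lies in every nontrivial normal subgroup of $\G$. Choose a maximal proper normal subgroup of $M$. Its finitely many $\G$-conjugates intersect trivially. So $M$ is a subdirect product of finitely many infinite simple groups, and is therefore a direct product of some of them.

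Suppose that $M=M_1\times M_2$ with both factors nontrivial. The action of $\G$ on $T$ is faithful, since its kernel has infinite index, and that of $M$ is cocompact, hence minimal. So neither $M_i$ fixes a point. As $M_1$ is finitely generated, it contains a loxodromic element, whose axis is preserved by $M_2$. But $M_2$ has no nontrivial finite quotient, so it maps trivially to the infinite dihedral group and fixes this axis pointwise. This is a contradiction.
\end{proof}

\section{From Local to Global}\label{sec:local}

In this section $m=q-1$ satisfies $m\geq5$ and $m\neq6$, the group $Q\leq\Aut(L)$ has order less than $m!/2$, and $H$ is a subgroup of $\Aut_Q(X)$, not necessarily closed.

\medskip
\noindent\textbf{\underline{Notation}:} For a set $\mathcal C$ of chambers, $H_{\mathcal C}$ is the group of $h\in H$ such that $hc=c$ and $\sigma(h,c)=1$ for all $c\in\mathcal C$. It acts on $P^*_s(c)$ for all $c\in\mathcal C$ and $s\in S$.

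\begin{defn}\label{def:large}
We say that $H$ is \emph{locally large} if the following hold.
\begin{enumerate}[label=(L\arabic*)]
\item For any chambers $c,c'$ there is $h\in H$ with $hc=c'$ and $\sigma(h,c)=1$.
\item For every chamber $c$, the group $H_c$ acts fully on $(P^*_s(c))_{s\in S}$.
\item If $c\neq c'$ lie in an $s$-panel $P$ and $t\nsim s$, then some element of $H_P$ acts nontrivially on $P_t(c)$ and trivially on every panel containing $c'$.
\end{enumerate}
\end{defn}

These conditions pass to overgroups of $H$ in $\Aut_Q(X)$. They concern only panels that are close together, and we first show that they propagate along galleries.

\begin{lemma}\label{lem:ends}
Let $H$ be locally large, let $s_0s_1\cdots s_{l+1}$ be a reduced word with $l\geq 0$, and let $c_0,\dots,c_l$ be a gallery of type $s_1\cdots s_l$. Then $H_{c_0,\dots,c_l}$ acts fully on $\big(P^*_{s_0}(c_0),P^*_{s_{l+1}}(c_l)\big)$.
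\end{lemma}

\begin{proof}
We shall use two consequences of Lemma~\ref{lem:full}(2).
\begin{enumerate}[label=(\alph*)]
\item If $K\leq H_c$ acts fully on $(P_s^*(c),\Omega_1,\dots,\Omega_j)$ and $d\in P^*_s(c)$, then $K\cap H_d$ acts fully on $(\Omega_1,\dots,\Omega_j)$. Indeed, the stabilizer of $d$ in $K$ does so, and $K\cap H_d$ is the kernel of the homomorphism $\sigma(\cdot,d)$ from this stabilizer to $Q$.
\item If $c\neq d$ lie in a panel $P$ and $K\leq H_{c,d}$ acts fully on a family of sets, then so does $K\cap H_P$. Indeed, we first pass to the kernel of the action on $P$, which has index at most $(m-1)!$, and then to the kernels of the maps $\sigma(\cdot,d')$, $d'\in P$, one at a time.
\end{enumerate}

We argue by induction on $l$. The case $l=0$ follows from (L2), so let $l\geq1$. Put $U_i=P^*_{s_i}(c_i)$ for $0\leq i\leq l-1$, and note that $c_{i-1}\in U_i$ when $i\geq1$. Both cases below rely on the following observation.

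\medskip
\noindent\textbf{Claim:} Suppose that $K\leq H_{c_{l-1}}$ acts fully on $(\Omega,\Omega')$, and put $K_i=K\cap H_{c_i,\dots,c_{l-1}}$. If $K_i$ acts fully on $(U_i,\Omega)$ and on $(U_i,\Omega')$ for $1\leq i\leq l-1$, then $K_0$ acts fully on $(\Omega,\Omega')$.

Indeed, $K_{l-1}=K$. If $i\geq1$ and $K_i$ acts fully on $(\Omega,\Omega')$, then it acts fully on $(U_i,\Omega,\Omega')$ by Lemma~\ref{lem:full}(1). By (a), $K_{i-1}$ then acts fully on $(\Omega,\Omega')$.

\medskip
\noindent\textbf{Case 1:} $s_l$ and $s_{l+1}$ are adjacent.

Take $K=H_{c_{l-1}}$, $\Omega=P^*_{s_l}(c_{l-1})$ and $\Omega'=P^*_{s_{l+1}}(c_{l-1})$. For $0\leq i\leq l-1$, the words $s_i\cdots s_{l-1}s_l$ and $s_i\cdots s_{l-1}s_{l+1}$ are reduced. By induction, $K_i$ acts fully on $(U_i,\Omega)$ and on $(U_i,\Omega')$. By (L2), the Claim and Lemma~\ref{lem:full}(1), $K_0$ acts fully on $(U_0,\Omega,\Omega')$. Since $c_l\in\Omega$, it follows from (a) that $H_{c_0,\dots,c_l}$ acts fully on $(U_0,\Omega')$. The coset $c_lG_{\{s_l,s_{l+1}\}}$ is a $q\times q$ grid whose rows and columns are panels. It identifies $\Omega'$ with $P^*_{s_{l+1}}(c_l)$, equivariantly for this group.

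\medskip
\noindent\textbf{Case 2:} $s_l\nsim s_{l+1}$.

Put $J=H_{c_0,\dots,c_l}$ and $\Omega=P^*_{s_{l+1}}(c_l)$. Apply the induction hypothesis and (a) to the galleries $c_0,\dots,c_{l-1}$ and $c_1,\dots,c_l$. This shows that $J$ acts fully on each of $U_0$ and $\Omega$. By Lemma~\ref{lem:full}(1), it suffices to derive a contradiction from the assumption that they are isomorphic $J$-sets.

By induction there is $h\in H_{c_0,\dots,c_{l-1}}$ with $d=hc_l\neq c_l$. Both $c_l$ and $d$ lie in $P=P_{s_l}(c_{l-1})$. The set $\Omega'=h\Omega$ equals $P^*_t(d)$ for some $t\nsim s_l$. Since $hU_0=U_0$, the sets $U_0$ and $\Omega'$ are isomorphic under $hJh^{-1}=H_{c_0,\dots,c_{l-1},d}$. Take $K=H_P$. Then $K_0\leq J\cap hJh^{-1}$, so $\Omega$ and $\Omega'$ are isomorphic $K_0$-sets.

On the other hand, $K$ acts fully on each of $\Omega$ and $\Omega'$ by (L2), (a) and (b). They are not isomorphic $K$-sets by (L3), so $K$ acts fully on the pair. For $1\leq i\leq l-1$, the words $s_i\cdots s_ls_{l+1}$ and $s_i\cdots s_lt$ are reduced. By induction and (b), $K_i$ acts fully on $(U_i,\Omega)$ and on $(U_i,\Omega')$. By the Claim, $K_0$ acts fully on $(\Omega,\Omega')$, which is the desired contradiction.
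\end{proof}

\begin{prop}\label{prop:global}
If $H$ is locally large, then its chamber stabilizers are infinite and each of its nontrivial normal subgroups is transitive on chambers. In particular, the closure of $H$ is nondiscrete and just noncompact.
\end{prop}

\begin{proof}
Let $c_0,\dots,c_l$ be a gallery of reduced type $s_1\cdots s_l$, with $l\geq1$. Then
\begin{equation}\label{eq:trans}
H_{c_0,\dots,c_{l-1}}\text{ is transitive on }P^*_{s_l}(c_{l-1}).
\end{equation}
For $l=1$ this is (L2). For $l\geq2$ it follows from Lemma~\ref{lem:ends} for the gallery $c_1,\dots,c_{l-1}$, together with (a) in its proof. Hence the groups $H_{c_0,\dots,c_i}$ decrease strictly with $i$. As $l$ is arbitrary, $H_{c_0}$ is infinite.

Let $1\neq N\lhd H$. The partition of the chambers into $N$-orbits is $H$-invariant. Call a panel \emph{collapsed} if it lies in one $N$-orbit. By (L2) the stabilizer of a panel is $2$-transitive on it, so a panel is collapsed as soon as two of its chambers are in the same orbit. By (L1), if one $s$-panel is collapsed then all are. Let $I$ be the set of such types $s$.

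Suppose that the ends of the gallery above are in the same orbit. By \eqref{eq:trans}, this orbit contains $P^*_{s_l}(c_{l-1})$. So $s_l\in I$, and the orbit contains $c_{l-1}$. Inductively, $s_1,\dots,s_l\in I$. Since $N$ moves some chamber, $I\neq\varnothing$.

Now let $s\in I$ and $t\nsim s$. Choose a chamber $c$, an element $g\in N$ with $gc\in P^*_s(c)$, and $d\in P_t^*(c)$. The gallery $d,c,gc,gd$ has type $tst'$ for some $t'$. If $t'\neq s$, this word is reduced and so $t\in I$. If $t'=s$, then $gd\in P_s(c)$, so $d$ and $c$ are in the same orbit and again $t\in I$. By irreducibility $I=S$, so $N$ is transitive on chambers. The last assertion follows because the closure of $H$ is locally large.
\end{proof}

For trees we recover a fact that goes back to \cite{BM1}.

\begin{cor}\label{cor:tree}
Let $T$ be the $n$-regular tree, $n\geq8$. Let $H\leq\Aut(T)$ be closed, nondiscrete and vertex-transitive, and suppose that each vertex stabilizer induces $\Sym(n)$ on the incident edges. Then $H$ is just noncompact.
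\end{cor}

\begin{proof}
The subdivision of $T$ is the building of thickness $n$ for the graph with two vertices and no edge. Its chambers correspond to the edges of $T$ and its panels to the vertices. We check that the type-preserving subgroup $H^+$ is locally large. It is edge-transitive, which is (L1). Since $H$ is transitive on paths of length two, if (L3) fails once then it fails everywhere. In that case, an element acting trivially on the panels at both ends of an edge does the same for each neighboring edge, and so is the identity. This would make $H$ discrete. Thus (L3) holds. The stabilizer of an edge in $H^+$ induces $\Sym(n-1)$ at either end, and the two actions are not isomorphic by (L3). This gives (L2).

Let $1\neq N\lhd H$. If $N\cap H^+=1$, then $N$ is generated by a central involution that inverts a unique edge, which is absurd. So $N$ is edge-transitive by Proposition~\ref{prop:global}.
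\end{proof}

\section{Constructing the Lattice}\label{sec:lattice}

Our strategy is as follows:
\begin{enumerate}
\item Take finitely many copies of $Y$, and let an involution act on each of them, either trivially or by exchanging two colors in one coordinate.
\item Splice the copies together along hyperplanes that these involutions fix. This gives a connected cover $Z$ of $Y$ with an involution $\iota$.
\item Amalgamate $\La$ with the group of lifts of $1$ and $\iota$ to $X$.
\end{enumerate}

\subsection{Diagrams and covers}
For $s\in S$ and $k\in F$, let $\eta(s,k)$ be the hyperplane of $Y$ dual to $e_s(\bar k)$. It consists of the points $y\in Y$ such that $y_s$ is the midpoint of $[k,*]$ and $y_t=k$ for all $t\nsim s$. It is embedded and two-sided. It is disjoint from $\eta(s',k')$ if $s\nsim s'$, and also if $s=s'$ and $k\neq k'$.

\begin{defn}
A \emph{diagram} over $F$ is a finite path graph, labeled as follows. Each edge has a type $s\in S$ and a color $k\in F\setminus\{0\}$. Each vertex is either \emph{blank} or has a label $(t,\tau)$, where $t\in S$ and $\tau$ is a transposition of $F$. We require that
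\begin{enumerate}[label=(D\arabic*)]
\item consecutive edges have different colors, and their types $s,s'$ satisfy $s=s'$ or $s\nsim s'$;
\item if an edge of type $s$ and color $k$ meets a vertex labeled $(t,\tau)$, then $s\nsim t$ and $\tau(k)=k$.
\end{enumerate}
The diagram is \emph{rich} if for all $s\nsim t$ and all transpositions $\tau$ of $F$, some edge of type $s$ joins a blank vertex to a vertex labeled $(t,\tau)$.
\end{defn}

Fix a diagram with vertex set $B$. For each $b\in B$ take a copy $Y_b$ of $Y$, called a \emph{sheet}. For each edge $bb'$, of type $s$ and color $k$, cut $Y_b$ and $Y_{b'}$ along $\eta(s,k)$, and glue each side in $Y_b$ to the opposite side in $Y_{b'}$. By (D1) the cuts in any one sheet are disjoint. The result is therefore a covering $p\colon Z\to Y$ of degree $|B|$. A lifted path changes sheet exactly when it crosses a cut of its current sheet.

If $b$ is blank, let $\alpha_b$ be the identity of $Y$. If $b$ is labeled $(t,\tau)$, let $\alpha_b$ apply $\tau$ to the coordinate $t$. By (D2), $\alpha_b$ is the identity on the carrier of each hyperplane along which $Y_b$ is cut. Hence the maps $\alpha_b$ assemble to a type-preserving automorphism $\iota$ of $Z$ with $\iota^2=1$.

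\begin{lemma}\label{lem:monodromy}
The cover $Z$ is connected. If $|B|$ is prime and some color appears on exactly one edge, then the monodromy group of $p$ is $\Sym(B)$.
\end{lemma}

\begin{proof}
Consider an edge $bb'$ of type $s$ and color $k$. Form a closed gallery at $\bar0$ by performing $t\to k$ for all $t\nsim s$, then $s\to k$, then $t\to0$ for all $t\nsim s$, and finally $s\to0$. It crosses $\eta(s,k)$ exactly once, and it crosses only hyperplanes of colors $0$ and $k$. No other cut of $Y_b$ or $Y_{b'}$ has either color, so the monodromy of this loop exchanges $b$ and $b'$. Thus $Z$ is connected. If no other edge has color $k$, this monodromy is a transposition. A transitive group of prime degree that contains a transposition is the symmetric group.
\end{proof}

Fix a covering $\pi\colon X\to Z$ with $p\pi=\kappa$. Let $C\leq\La$ be its deck group, which has index $|B|$. Let $\widehat C$ be the group of all lifts to $X$ of $1$ and $\iota$. If $\iota\neq1$ then $[\widehat C:C]=2$.

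\begin{lemma}\label{lem:large}
If $q\geq6$, $q\neq7$ and the diagram is rich, then $H=\langle\La,\widehat C\rangle$ is locally large.
\end{lemma}

\begin{proof}
Suppose that an $s$-panel of $Z$ has chambers in more than one sheet. Each of these sheets has a cut of type $s$. By (D2), $\iota$ then preserves the $s$-coordinate of every chamber in the panel.

Let $c$ be a chamber of $X$ such that $\iota$ fixes $\pi(c)$, and let $g$ be the lift of $\iota$ that fixes $c$. The chambers in an $s$-panel are distinguished by their $s$-coordinates, so the previous paragraph gives the following.
\begin{itemize}
\item If $\pi(c)$ lies in a blank sheet, then $g$ acts trivially on every panel containing $c$.
\item If $\pi(c)$ lies in a sheet labeled $(t,\tau)$, then $g$ acts by $\tau$ on $P_t(c)$ and trivially on the other panels containing $c$.
\end{itemize}

Let $x\in F^S$, let $t\in S$, and let $\tau$ be a transposition that fixes $x_t$. By richness, the second case occurs for $(t,\tau)$ at some chamber over $x$. Conjugating by $\La$, we find an element of $H$ with the same behavior at every chamber over $x$. This proves (L2). Any two chambers in a panel are exchanged by such an element, based at a third chamber of the panel. Composing these along a gallery proves (L1).

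For (L3), take an edge of type $s$ and color $k$ that joins a blank vertex $b$ to a vertex $b'$ labeled $(t,\tau)$. Consider the lift to $Z$ of the $s$-panel of $\bar k$ whose center is in $Y_b$. Its chamber over $\bar k$ lies in $Y_{b'}$, its other chambers lie in $Y_b$, and $\iota$ fixes all of them. Lifting to $X$, the two cases above give (L3) for one pair $(c,c')$ in an $s$-panel. By (L1) and (L2), every other such pair is the image of this one under an element $h\in H$ with $\sigma(h,c)=1$, and we conjugate by $h$.
\end{proof}

\subsection{The lattice}\label{sec:choice}
Assume now that $q\geq9$, and put $F_0=\{0,\dots,5\}$.

\begin{lemma}\label{lem:diagram}
There is a rich diagram $\D$ over $F$, with a prime number $n\geq11$ of vertices and with blank last vertex, that has the following properties. An initial segment $\D_0$ of $\D$ is a rich diagram over $F_0$. The edge following $\D_0$ has color $8$, and all other edges have colors in $\{1,\dots,5\}$.
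\end{lemma}

\begin{proof}
For $s\nsim t$ and a transposition $\tau$, consider the path with two edges of type $s$, blank ends, and middle vertex labeled $(t,\tau)$. List these paths for all transpositions of $F_0$, and then again for all transpositions of $F$. Join each path to the next by at least one edge, adding only blank vertices. By irreducibility, the types of the new edges can be chosen as (D1) requires. Let $\D_0$ end where the first list ends. Add blank vertices at the far end, repeating the last type, until the number of vertices is a prime $n\geq11$.

Give the edge following $\D_0$ the color $8$, and color the other edges in order from $\{1,\dots,5\}$. Each edge has at most one labeled end. It must avoid the color of the previous edge and at most two further colors, so a choice is always available.
\end{proof}

From now on $Z$, $\iota$, $C$ and $\widehat C$ are those of $\D$. Define
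$$\G=\La*_C\widehat C.$$
This group acts on $X$ through the given actions of $\La$ and $\widehat C$. Its Bass--Serre tree is the subdivision of an $n$-regular tree $T$. The action on $T$ is vertex-transitive, and $\La$ is a vertex stabilizer. Since $\La$ acts faithfully, properly and cocompactly on $X$, the same is true of the diagonal action of $\G$ on $X\times T$.

\begin{prop}\label{prop:ji}
The group $\G$ is just infinite.
\end{prop}

\begin{proof}
Let $H_1$ and $H_2$ be the closures of the images of $\G$ in the automorphism groups of $X$ and $T$. They act properly and cocompactly on connected locally finite complexes, so they are compactly generated. Moreover, $\G$ is a cocompact lattice in $H_1\times H_2$ with dense projections. By Lemma~\ref{lem:large} and Proposition~\ref{prop:global}, $H_1$ is nondiscrete and just noncompact.

Suppose that $H_2$ is discrete. Then the kernel of the action on $T$ is a finite index subgroup of $\La$ that is normal in $\G$. By Proposition~\ref{prop:global} it is transitive on the chambers of $X$. This is impossible, because $\La$ preserves $\kappa^{-1}(\bar0)$. So $H_2$ is nondiscrete. The action of $\La$ on the edges at its fixed vertex is the action on $\La/C$, whose image is $\Sym(n)$ by Lemma~\ref{lem:monodromy}. By Corollary~\ref{cor:tree}, $H_2$ is just noncompact. Now apply Theorem~\ref{thm:NST}.
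\end{proof}

\section{Residual Finiteness and Simplicity}\label{sec:nonRF}

No edge of $\D$ has color $6$ or $7$, and no label of $\D_0$ moves these colors. We use them to exhibit an inseparable subgroup as a centralizer.

Let $Z_0$ be the part of $p^{-1}(Y(F_0))$ that lies in the sheets of $\D_0$. The cut of color $8$ misses $Y(F_0)$. Hence $Z_0$ is precisely the cover of $Y(F_0)$ associated to $\D_0$. It is connected and $\iota$-invariant. Let $X_0$ be a component of $\pi^{-1}(Z_0)$, which is a building of thickness $6$. Let $\La_0\cong\pi_1Y(F_0)$ be its stabilizer in $\La$, let $g_0$ be a lift of $\iota$ that preserves $X_0$, and set
$$\G_0=\langle\La_0,g_0\rangle\leq\G.$$
This group is finitely generated. Its image in the automorphism group of $X_0$ is locally large, by Lemma~\ref{lem:large} applied to $\D_0$.

For each $s\in S$ fix a type $t=t(s)\nsim s$. For $x\in F_0^S$, let $\ell^s_x$ be the closed gallery in $Y$ that starts at $x$ and follows the instructions
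$$s\to6,\qquad t\to6,\qquad s\to7,\qquad t\to x_t,\qquad s\to x_s.$$
As an edge path, it runs along $e_s(x)$ to the center of the $s$-panel of $x$, traverses a loop based at that center, and returns along $e_s(x)$. We call this loop the \emph{core} of $\ell^s_x$. For a chamber $c$ of $X_0$, let $h^s_c\in\La$ be the element that takes $c$ to the end of the lift of $\ell^s_{\kappa(c)}$ starting at $c$.

\begin{lemma}\label{lem:equiv}
We have $\gamma h^s_c\gamma^{-1}=h^s_{\gamma c}$ in $\G$, for all $\gamma\in\G_0$, all $s\in S$, and all chambers $c$ of $X_0$.
\end{lemma}

\begin{proof}
For $\gamma\in\La_0$ this is clear, so it suffices to treat $g_0$. Let $x=\kappa(c)$. Every edge of the core of $\ell_x^s$ has type $s$ or $t$, and is incident to a chamber with $s$-coordinate $6$ or $7$. Since $s\nsim t$, such an edge can be dual to $\eta(s,k)$ or $\eta(t,k)$ only if $k\in\{6,7\}$. So the core crosses no cut. Therefore the lift of $\ell^s_x$ to $Z$ starting at $\pi(c)$ is closed, and $h^s_c\in C$.

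The core lifts into a single sheet $Y_b$, where $b$ is a vertex of $\D_0$. As $\alpha_b$ does not move the colors $6$ and $7$, the map $\iota$ takes our lift of $\ell^s_x$ to the lift of $\ell^s_{\kappa(g_0c)}$ starting at $\pi(g_0c)$. Hence $g_0h^s_cc=h^s_{g_0c}g_0c$. The elements $g_0h_c^sg_0^{-1}$ and $h^s_{g_0c}$ of $C$ thus agree at $g_0c$, and so they are equal. This identity holds in $\widehat C$, and therefore in $\G$.
\end{proof}

\begin{lemma}\label{lem:inj}
If $c,c'$ are chambers of $X_0$ with $h^s_c=h^s_{c'}$ for all $s\in S$, then $c=c'$.
\end{lemma}

\begin{proof}
The hyperplanes of $X$ of type $s$ are pairwise disjoint. Let $T_s$ be their dual tree. Its edges have colors, and the image of $X_0$ is a subtree whose edges have colors in $F_0$. Let $v_s(c)\in T_s$ be the image of the center of $P_s(c)$. We have $v_s(c)=v_s(c')$ if and only if $c^{-1}c'\in G_{\st(s)}$, where $\st(s)$ consists of $s$ and its neighbors.

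The core of $\ell^s_{\kappa(c)}$ crosses four hyperplanes of type $s$, of colors $6,6,7,7$. They are distinct in $Y$, because those of equal color have different $t$-coordinates. So the bi-infinite lift of the core through the center of $P_s(c)$ projects to a path in $T_s$ without backtracking, which is the axis of $h^s_c$. All edges of this axis have color $6$ or $7$. Hence it meets the image of $X_0$ in the single vertex $v_s(c)$.

It follows that $h^s_c$ determines $v_s(c)$, and so $c^{-1}c'\in\bigcap_sG_{\st(s)}$. This group is trivial, since $\bigcap_s\st(s)=\varnothing$ by irreducibility.
\end{proof}

\begin{prop}\label{prop:nonRF}
The group $\G$ is not residually finite.
\end{prop}

\begin{proof}
Fix a chamber $c$ of $X_0$ and let $A$ be its stabilizer in $\G_0$. Since $X_0$ is locally finite, $A$ is commensurated in $\G_0$. By Lemmas~\ref{lem:equiv} and~\ref{lem:inj}, $A$ is the intersection of $\G_0$ with the centralizer of $\{h^s_c:s\in S\}$.

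If $\G$ were residually finite, then $A$ would be separable in $\G_0$. By Lemma~\ref{lem:sep}, a finite index subgroup of $A$ would be normal in $\G_0$, and would therefore fix every chamber of $X_0$. So $A$ would act on $X_0$ through a finite group. This contradicts Proposition~\ref{prop:global}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Propositions~\ref{prop:ji} and~\ref{prop:nonRF} and Lemma~\ref{lem:simple}, the intersection $M$ of the finite index subgroups of $\G$ is simple and has finite index. So it acts cocompactly on $X\times T$. It lies in the subgroup of index two that preserves the bipartition of $T$. Thus the stabilizer in $M$ of any point of $T$ is conjugate into $\La$, which acts freely on $X$. Hence $M$ acts freely on $X\times T$.
\end{proof}

\section{Examples in Every Dimension}\label{sec:examples}

Let $M$ be the group of Theorem~\ref{thmA}. The quotient $M\backslash(X\times T)$ is a finite classifying space. For a free cocompact action on a contractible complex, the cohomological dimension of the group is the top degree in which the compactly supported cohomology of the complex is nonzero \cite[Chapter VIII]{Brown}. The cohomology $H^*_c(T)$ is concentrated in degree one, where it is free abelian and nonzero. The K\"unneth formula therefore gives
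\begin{equation}\label{eq:cd}
\cd M=\cd\La+1.
\end{equation}
Below we write $\La_L$ for the group $\La$ defined by a graph $L$, irreducible or not, with $q=9$.

\begin{proof}[Proof of Theorem~\ref{thmC}]
(1) Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} constructed graphs $L$ without induced $4$-cycles whose right-angled Coxeter groups have arbitrarily large virtual cohomological dimension. The group $\La_L$ contains $\pi_1Y(\{0,1\})$, which has finite index in that Coxeter group. So $\cd\La_L$ is unbounded on such graphs.

Deleting a vertex $s$ lowers $\cd\La_L$ by at most one. Indeed, $\La_L$ acts on the tree $T_s$, and its stabilizers virtually embed in $G_{S\setminus\{s\}}$. By deleting vertices one at a time, we find a graph without induced $4$-cycles for which $\cd\La_L=d-1$. Now add an isolated vertex. This makes the graph irreducible and creates no $4$-cycle. It replaces $G$ by $G*\Z/q$, so it does not change $\cd\La_L\geq1$. For this graph $X$ is $\delta$-hyperbolic, and $\cd M=d$ by \eqref{eq:cd}. Both factor actions are of general type: $M$ is cocompact on $T$ and fixes no end, as it has no nontrivial homomorphism to $\Z$, and $M\cap\La$ is a nonelementary hyperbolic group acting geometrically on $X$.

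(2) Let $L$ be the join of $d-1$ pairs of nonadjacent vertices, together with an isolated vertex. Then $G=(\Z/q*\Z/q)^{d-1}*\Z/q$, so $\cd\La=d-1$ and $\cd M=d$. Partition $S$ into the $d-1$ pairs, adding the isolated vertex to the first of them. For each part $I$, the hyperplanes with types in $I$ are pairwise disjoint. Since $M$ preserves types, it acts on their dual tree $T_I$. The combinatorial distance in $X$ counts separating hyperplanes, so it is the sum of the distances in these trees. Thus the orbits of $M$ in $T\times\prod_IT_I$ are quasi-isometrically embedded.

If $s\nsim t$ lie in $I$, then the chambers in $G_{\{s,t\}}$ span a subdivided $q$-regular tree that embeds in $T_I$. The group $M\cap\La\cap G_{\{s,t\}}$ acts freely and cocompactly on it. So the action on $T_I$ is of general type, as is the action on $T$. Finally, $M$ is torsion-free, so a proper action on a product of $j$ trees is free and forces $d=\cd M\leq j$.
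\end{proof}

The \emph{double} of a graph is obtained by replacing each vertex $v$ by two nonadjacent vertices $v',v''$, and each edge by the four corresponding edges.

\begin{lemma}\label{lem:raag}
Let $A$ be a finitely generated right-angled Artin group, and let $G$ be the graph product of copies of $\Z/q$ over the double of its defining graph. Then $A$ embeds in every finite index subgroup of $G$.
\end{lemma}

\begin{proof}
The group $G$ is the graph product of the groups $G_{v'}*G_{v''}$ over the defining graph of $A$. A finite index subgroup of $G$ contains an infinite cyclic subgroup of each of these vertex groups. By the normal form, these cyclic subgroups generate a copy of $A$.
\end{proof}

Now apply Theorem~\ref{thmA} to the double together with an isolated vertex. Since $M\cap\La$ has finite index in $G$, the torsion-free simple group $M$ contains $A$. This proves the second statement of Theorem~\ref{thmB}.

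\section{Virtually Special Groups}\label{sec:virtual}

A virtually special group embeds in $A^j\rtimes\Sym(j)$ for some finitely generated right-angled Artin group $A$ and some $j\geq3$, by the usual induction from a finite index subgroup. Put $\nu=j+2$ and $Q=\Alt(\nu)$. Letting odd permutations exchange the two extra indices embeds $A^j\rtimes\Sym(j)$ in $A^\nu\rtimes Q$. So it suffices to embed the latter group. Enlarging $A$, we assume that its defining graph has at least $\nu$ vertices.

Let $L_0$ be the double of this graph. Let $L$ be the join of $\nu$ copies of $L_0$, together with an isolated vertex $r$. The group $Q$ acts on $L$ by permuting the copies. Take $q=|S|$, so that $q\geq10$ and $|Q|<(q-1)!/2$. The group $Q$ acts on $Y$ by permuting coordinates, and the group of all lifts of its elements to $X$ is $\La^Q=\La\rtimes Q$. Here the subgroup $Q$ fixes the chamber $1\in G$, which lies over $\bar0$. Edges of type $r$ lie in no square, so their midpoints are hyperplanes, and each such edge separates $X$.

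A lattice built $Q$-equivariantly would map onto $Q$, and its simple subgroup would lie in the kernel. We avoid this by twisting the lifts of $\iota$ along certain edges of type $r$.

\subsection{An equivariant cover}
Take the diagram $\D$ of Lemma~\ref{lem:diagram}. Extend it by an edge of type $r$, with a color in $\{1,\dots,5\}$ allowed by (D1), and a blank last vertex. For each $u\in Q$ take a copy of the extended diagram in which $u$ has been applied to all types, and call it the \emph{arm} $u$. Take also a \emph{tail}: a diagram with at least two vertices, all blank, and all edges of type $r$. Its last edge has color $9$ and its other edges have colors in $\{1,\dots,5\}$. Call its first vertex $b_0$ and its last vertex $b_*$. Choose its length so that the total number $n$ of vertices in the arms and the tail is prime.

Splice the sheets of each of these diagrams as in Section~\ref{sec:lattice}. Fix a chamber $y\in F^S$ with pairwise distinct coordinates. For each $u\in Q$, splice $Y_{b_0}$ to the last sheet of the arm $u$ along the midpoint of $e_r(uy)$. We obtain a cover $p\colon Z\to Y$ of degree $n$ with an involution $\iota$. The action of $Q$ on $Y$ lifts to an action on $Z$ that permutes the arms, preserves each sheet of the tail, and commutes with $\iota$.

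The sheet $Y_{b_0}$ and the last sheets of the arms are cut only at edges of type $r$, at most once in each panel and never in the $r$-panel of $\bar0$. They therefore remain connected after cutting. Together with Lemma~\ref{lem:monodromy}, this shows that $Z$ is connected. The loop associated in the proof of that lemma to the edge of color $9$ uses only the colors $0$ and $9$. It avoids the edges $e_r(uy)$, so its monodromy is a transposition. Thus $p$ has monodromy group $\Sym(n)$.

Fix $\pi\colon X\to Z$ with $p\pi=\kappa$. In this section, $C\leq\La^Q$ denotes the group of lifts of the elements of $Q$ acting on $Z$. It has index $n$, and $\La$ acts on $\La^Q/C$ by the monodromy of $p$.

\subsection{Twisted lifts}
Choose $x\in F_0^S$ whose restrictions $x^1,\dots,x^\nu$ to the copies of $L_0$ satisfy $x^1=x^2$ and $x^3=x^4$, and are otherwise distinct. Let $z$ be obtained from $x$ by setting the $r$-coordinate equal to $6$. The stabilizer of $z$ in $Q$ is generated by the involution $w=(1\,2)(3\,4)$.

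Let $E$ be the set of edges of $X$ that lie over the edges $e_r(uz)$, $u\in Q$, of the sheet $Y_{b_*}$. The stabilizer in $C$ of an edge $e\in E$ is generated by an involution $\rho_e$, which fixes $e$ pointwise. Every lift $f$ of an element of $Q\times\langle\iota\rangle$ preserves $E$ and normalizes $C$, so $f\rho_ef^{-1}=\rho_{fe}$. Removing the interiors of the edges in $E$ divides $X$ into \emph{blocks}, which are arranged in a tree.

\begin{defn}
A \emph{twisted lift} is a cubical map $g\colon X\to X$ together with a lift $g_\B$ of an element of $\iota Q$ for each block $\B$, such that $g=g_\B$ on $\B$, and $g_{\B'}=g_\B\rho_e$ whenever $e\in E$ joins $\B$ to $\B'$.
\end{defn}

Any choice of $g_\B$ for one block extends uniquely to a twisted lift. Since $g_\B$ and $g_{\B'}$ agree on $e$, the map $g$ is a local isomorphism. Hence it is an automorphism of $X$, and it lies in $\Aut_Q(X)$. It does not lie in $C$, because $\sigma(g,\cdot)$ is not constant. The product of a twisted lift and an element of $C$, in either order, is a twisted lift. For two twisted lifts $g$ and $g'$ we have
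$$g_{g'\B'}\,g'_{\B'}=g_{g'\B}\,\rho_{g'e}\,g'_\B\,\rho_e=g_{g'\B}\,g'_\B,$$
so $gg'\in C$. Thus $C$ and the twisted lifts form a group $\widehat C$ in which $C$ has index two.

If $g$ is a twisted lift and $h\in C$ takes a chamber $d\in\B$ to a chamber of $\B'$, then
\begin{equation}\label{eq:conj}
ghg^{-1}=g_{\B'}\,h\,g_\B^{-1}.
\end{equation}
Indeed, both sides lie in $C$, and they agree on $gd$ and the edges incident to it. An element of $\La^Q$ is determined by this information.

Define $\G=\La^Q*_C\widehat C$. As in Section~\ref{sec:choice}, it acts faithfully, properly and cocompactly on $X\times T$, where $T$ is the $n$-regular tree.

\begin{prop}\label{prop:virtsimple}
The intersection $M$ of the finite index subgroups of $\G$ is simple and has finite index.
\end{prop}

\begin{proof}
We check that the earlier proofs apply, working in the arm $1$.

The proof of Lemma~\ref{lem:large} uses a lift of $\iota$ only on one panel and the panels that meet it, around a chamber lying over a sheet of $\D$. These panels contain no edge of $E$, so they lie in one block. On that block, the lift agrees with a twisted lift. The additional cuts join blank sheets, so the first paragraph of that proof remains valid. Hence the image of $\G$ in $\Aut_Q(X)$ is locally large. The proof of Proposition~\ref{prop:ji} now applies with $\La^Q$ as the vertex stabilizer, since $\La^Q$ also preserves $\kappa^{-1}(\bar0)$. So $\G$ is just infinite.

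Define $X_0$, $\La_0$ and the elements $h_c^s$ as in Section~\ref{sec:nonRF}, using the segment $\D_0$ of the arm $1$. The complex $X_0$ and the galleries defining the $h^s_c$ lie in a single block $\B$. Let $g_0$ be a twisted lift such that $(g_0)_\B$ is a lift of $\iota$ that preserves $X_0$, and put $\G_0=\langle\La_0,g_0\rangle$. This group acts on $X_0$ as before. By \eqref{eq:conj}, $g_0$ conjugates each $h^s_c$ exactly as $(g_0)_\B$ does. So Lemma~\ref{lem:equiv} still holds, and Lemma~\ref{lem:inj} is unchanged. As in Proposition~\ref{prop:nonRF}, $\G$ is not residually finite. We conclude by Lemma~\ref{lem:simple}.
\end{proof}

\begin{lemma}\label{lem:Q}
The subgroup $Q\leq\La^Q$ is contained in $M$.
\end{lemma}

\begin{proof}
The group $M\cap\G_0$ is normal and of finite index in $\G_0$. By Proposition~\ref{prop:global}, it is transitive on the chambers of $X_0$. Choose chambers $c$ and $c'$ of $X_0$ over $x$ and $\bar0$. By Lemma~\ref{lem:equiv}, $h^r_c$ and $h^r_{c'}$ are conjugate by an element of $M$. Hence
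$$\mu=h^r_c\,(h^r_{c'})^{-1}\in M\cap\La.$$
The conjugacy class of $\mu$ in $\La$ is represented by a closed gallery in $Y$ made of $\ell^r_x$, the reverse of $\ell^r_{\bar0}$, and paths in $Y(F_0)$. This gallery uses only the colors $0,\dots,7$. It traverses four edges of type $r$ and color $6$. One of them is $e_r(z)$. The other three are based at chambers that either have two coordinates equal to $6$ or are fixed by $Q$, so they are not $Q$-translates of $e_r(z)$.

The only cut of $Y_{b_*}$ has color $9$, so our gallery lifts to a closed gallery inside this sheet. Lift it further to $X$. We get a gallery from a chamber $d$ to $\mu'd$, where $\mu'$ is a deck transformation of $\pi$ that is conjugate to $\mu$ in $\La$. In particular, $\mu'\in M$. This gallery crosses exactly one edge $e\in E$, and crosses it once.

Let $f$ be the lift of $\iota$ that fixes $d$. Since $b_*$ is blank, $f$ fixes the whole gallery. So it commutes with both $\mu'$ and $\rho_e$. Let $g$ be the twisted lift with $g_\B=f$, where $\B$ is the block of $d$. By \eqref{eq:conj},
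$$g\mu'g^{-1}=f\rho_e\mu'f^{-1}=\rho_e\mu'.$$
As $M$ is normal in $\G$, we conclude that $\rho_e\in M$.

The element $\rho_e$ is a lift of $w$ that fixes a chamber over $z$. There is a path in $Y$ from $z$ to $\bar0$ that $w$ fixes pointwise: move the coordinates of all copies of $L_0$ to $0$, moving copies $1,2$ in unison and copies $3,4$ in unison, and then perform $r\to0$. Lifting this path shows that $\rho_e$ fixes a chamber over $\bar0$. Hence $\rho_e$ is conjugate under $\La$ to $w\in Q\leq\La^Q$, and so $w\in M$. Since $Q$ is simple, $Q\leq M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The second statement was proved in Section~\ref{sec:examples}. For the first, let $G^1,\dots,G^\nu\leq G$ be the subgroups generated by the vertex groups of the $\nu$ copies of $L_0$. They generate their direct product. The group $Q$ permutes them transitively by conjugation, and the stabilizer of the index $1$ centralizes $G^1$.

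The subgroup $M\cap\La\cap G^1$ has finite index in $G^1$, so it contains a copy of $A$ by Lemma~\ref{lem:raag}. This copy and $Q$ generate $A^\nu\rtimes Q$, which lies in $M$ by Lemma~\ref{lem:Q}. By Proposition~\ref{prop:virtsimple}, $M$ is simple and acts properly and cocompactly on the CAT(0) cube complex $X\times T$.
\end{proof}

\begin{thebibliography}{BBMZ23}

\bibitem[AB08]{AB} P.~Abramenko and K.~S. Brown, \emph{Buildings: Theory and Applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem[Ago13]{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[AL]{AL} M.~Amir and N.~Lazarovich, preprint on simple lattices in products of Davis complexes.

\bibitem[BS06]{BS} U.~Bader and Y.~Shalom, \emph{Factor and normal subgroup theorems for lattices in products of groups}, Invent. Math. 163 (2006), 415--454.

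\bibitem[BBM20]{BBM} J.~Belk, C.~Bleak and F.~Matucci, \emph{Embedding right-angled Artin groups into Brin--Thompson groups}, Math. Proc. Cambridge Philos. Soc. 169 (2020), 225--229.

\bibitem[BBMZ23]{BBMZ} J.~Belk, C.~Bleak, F.~Matucci and M.~C.~B. Zaremsky, \emph{Hyperbolic groups satisfy the Boone--Higman conjecture}, arXiv:2309.06224.

\bibitem[Bro82]{Brown} K.~S. Brown, \emph{Cohomology of Groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem[BM00a]{BM1} M.~Burger and S.~Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. Inst. Hautes \'Etudes Sci. 92 (2000), 113--150.

\bibitem[BM00b]{BM2} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. Inst. Hautes \'Etudes Sci. 92 (2000), 151--194.

\bibitem[CKRW20]{CKRW} P.-E. Caprace, P.~H. Kropholler, C.~D. Reid and P.~Wesolek, \emph{On the residual and profinite closures of commensurated subgroups}, Math. Proc. Cambridge Philos. Soc. 169 (2020), 411--432.

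\bibitem[CR09]{CR} P.-E. Caprace and B.~R\'emy, \emph{Simplicity and superrigidity of twin building lattices}, Invent. Math. 176 (2009), 169--221.

\bibitem[Dav98]{Davis} M.~W. Davis, \emph{Buildings are CAT(0)}, in: Geometry and Cohomology in Group Theory (Durham, 1994), London Math. Soc. Lecture Note Ser. 252, Cambridge Univ. Press, 1998, 108--123.

\bibitem[FB25]{FB} T.~Fern\'os and S.~H. Balasubramanya, \emph{Acylindricity in Higher Rank, Part I: Fundamentals}, arXiv:2512.21936.

\bibitem[FFS25]{FS} F.~Fournier-Facio and B.~Sun, preprint on the dimensions of finitely generated simple groups, 2025.

\bibitem[HW08]{HW1} F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem[HW10]{HW2} F.~Haglund and D.~T. Wise, \emph{Coxeter groups are virtually special}, Adv. Math. 224 (2010), 1890--1903.

\bibitem[Hug21]{Hughes} S.~Hughes, \emph{Graphs and complexes of lattices}, arXiv:2104.13728.

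\bibitem[J\'S03]{JS} T.~Januszkiewicz and J.~\'Swi\c{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. 78 (2003), 555--583.

\bibitem[Mei96]{Meier} J.~Meier, \emph{When is the graph product of hyperbolic groups hyperbolic?}, Geom. Dedicata 61 (1996), 29--41.

\bibitem[NR98]{NR} G.~A. Niblo and L.~D. Reeves, \emph{The geometry of cube complexes and the complexity of their fundamental groups}, Topology 37 (1998), 621--633.

\bibitem[\'Swi06]{Sw} J.~\'Swi\c{a}tkowski, \emph{Regular path systems and (bi)automatic groups}, Geom. Dedicata 118 (2006), 23--48.

\bibitem[TMW25]{TW} T.~Titz Mite and S.~Witzel, \emph{Non-residually finite $\widetilde C_2$-lattices}, preprint, 2025.

\bibitem[Wis07]{Wise} D.~T. Wise, \emph{Complete square complexes}, Comment. Math. Helv. 82 (2007), 683--724.

\end{thebibliography}
\end{document}
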